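\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate,hyperref}
\usepackage{times}

\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bZ}{{\mathbf{Z}}}
\newcommand{\bO}{{\mathbf{O}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\w}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\nor}{\trianglelefteq}
\newcommand{\cent}[2]{\mathbf{C}_{#1}(#2)}
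\newcommand{\norm}[2]{\mathbf{N}_{#1}(#2)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\numberwithin{equation}{section}

\begin{document}

\title{Invariant characters in invariant blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Coprime action, blocks, Brauer characters, height zero, Glauberman correspondence}

\subjclass[2020]{20C15, 20C20, 20C33}

\begin{abstract}
Let a finite group $A$ act on a finite group $G$. If $(|A|,|G|)$ is a power of $p$, then every $A$-invariant $p$-block of $G$ has $A$-invariant ordinary and Brauer characters of height zero. If the action is coprime, we count the $A$-invariant irreducible Brauer characters in each block. In particular, Navarro's conjecture $|\IBr_A(G)|=|\IBr(\cent GA)|$ holds for all primes.
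\end{abstract}

\maketitle

\section{Introduction}

Let a finite group $A$ act by automorphisms on a finite group $G$. When the two orders are coprime, the set $\Irr_A(G)$ of $A$-invariant irreducible characters of $G$ is described by the Glauberman--Isaacs correspondence, a canonical bijection $\chi\mapsto\chi^*$ onto $\Irr(\cent GA)$. Much less is known modulo a prime $p$. In \cite{Nav94} Navarro asked whether every $A$-invariant $p$-block contains an $A$-invariant irreducible character, and whether the set $\IBr_A(G)$ of $A$-invariant irreducible Brauer characters has the same size as $\IBr(\cent GA)$.

Malle, Navarro and Sp\"ath \cite{MNS} answered the first question: under coprime action, an invariant block contains at least one invariant ordinary character and at least one invariant Brauer character. The second has become known as Navarro's conjecture. It holds for cyclic $A$ by Brauer's permutation lemma, and for $p$-solvable $G$ by Uno \cite{Uno}. Sp\"ath and Vallejo \cite{SV} reduced it to an inductive condition on simple groups. Following work on that condition in \cite{NST,FR,FS}, Feng and Wu \cite{FW} recently proved the conjecture for $p>3$. For individual blocks, Feng and Vallejo \cite{FV} determined when the principal block has just one invariant irreducible character.

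We strengthen the theorem of \cite{MNS} in two ways. First, the invariant characters can be taken of height zero, and coprimeness is only needed away from $p$.

\begin{thm} \label{thm:height}
 Let $p$ be a prime, and let the finite group $A$ act on the finite group $G$, where $(|A|,|G|)$ is a power of $p$ (possibly $1$). For a $p$-block $B$ of $G$ the following are equivalent:
 \begin{itemize}
  \item[\rm(i)] $B$ is $A$-invariant,
  \item[\rm(ii)] some $\chi\in\Irr(B)$ of height zero is $A$-invariant,
  \item[\rm(iii)] some $\phi\in\IBr(B)$ of height zero is $A$-invariant.
 \end{itemize}
\end{thm}

No other common prime divisor can be allowed, even if heights are ignored; see Example~\ref{ex:sharp}. Second, for coprime actions we find the exact number of invariant Brauer characters in a block.

\begin{thm} \label{thm:count}
 Let the finite group $A$ act on the finite group $G$ with $(|A|,|G|)=1$. Let $p$ be any prime and $B$ an $A$-invariant $p$-block of $G$. Then there are distinct $p$-blocks $c_1,\ldots,c_t$ of $\cent GA$, with $t\ge1$, such that
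 \[ \{\chi^*\mid\chi\in\Irr_A(B)\}=\bigcup_{i=1}^t\Irr(c_i)\qquad\text{and}\qquad |\IBr_A(B)|=\sum_{i=1}^t|\IBr(c_i)|. \]
\end{thm}

Summing over $B$ gives Navarro's conjecture, including the open cases $p=2$ and $p=3$.

\begin{cor} \label{cor:navarro}
 If $A$ acts coprimely on $G$, then $|\IBr_A(G)|=|\IBr(\cent GA)|$ for every prime $p$. Hence the actions of $A$ on $\IBr(G)$ and on the $p$-regular classes of $G$ are permutation isomorphic.
\end{cor}

The last assertion follows from the first, applied to all subgroups of $A$, by \cite[(13.10), (13.23)]{Isa}.

Our proof of Theorem~\ref{thm:count} does not go through the inductive condition of \cite{SV}, and it does not yield a canonical bijection. We reduce to a configuration in which $A$ can be exchanged for a cyclic group with the same fixed points, the same invariant characters and the same Glauberman correspondence. Apart from the claim $t\ge1$, the only facts about simple groups that enter are the odd order theorem and the cyclicity of their coprime automorphism groups.

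Section~\ref{sec:qs} proves a strong form of Theorem~\ref{thm:height} for central products of quasi-simple groups. Section~\ref{sec:dade} uses Dade's ramification group to compare the Clifford theory of all ordinary and Brauer characters in a block of a normal subgroup. Section~\ref{sec:glau} relates the Glauberman--Isaacs correspondence to blocks and to Clifford theory, and Section~\ref{sec:cyc} carries out the exchange of $A$. Both theorems are then proved by induction in Section~\ref{sec:red}.

\section{Height zero characters of quasi-simple groups} \label{sec:qs}

Our notation follows \cite{Isa} and \cite{Nav}, and blocks and Brauer characters refer to the fixed prime $p$. For a block $B$ of $G$ with defect group $D$ put $\nu(B)=|G:D|_p$. This is the least value of $\chi(1)_p$ both on $\Irr(B)$ and on $\IBr(B)$, and the characters attaining it are those of height zero. By Glauberman's lemma we mean \cite[(13.8), (13.9)]{Isa}, whose solvability hypothesis is automatic by the odd order theorem.

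Call an inclusion $G\nor\Gamma$ \emph{admissible} if $(|\Gamma:G|,|G|)$ is a power of $p$. In that case every $\Gamma$-invariant $\phi\in\IBr(G)$ extends to $\Gamma$ by \cite[(8.11), (8.13), (8.29)]{Nav}. A $\Gamma$-invariant $\chi\in\Irr(G)$ extends to $\Gamma$ as soon as it extends to $GP$ for some $P\in\Syl_p(\Gamma)$, by \cite[(6.28), (11.31)]{Isa}. We start from a well-known fact.

\begin{lem} \label{lem:pgroup}
 Let $N\nor G$ with $G/N$ a $p$-group, and let $b\in\Bl(N)$ be $G$-invariant. Then $\Irr(b)$ and $\IBr(b)$ each contain a character of height zero that extends to $G$.
\end{lem}

\begin{proof}
The unique block $B$ covering $b$ has $\nu(B)=\nu(b)$ by \cite[(9.17)]{Nav}. Let $\chi$ be an ordinary or Brauer character of height zero in $B$, and $\theta$ an irreducible constituent of $\chi_N$. Then $\chi(1)/\theta(1)$ is a power of $p$, while $\theta(1)_p\ge\nu(b)=\chi(1)_p$. So $\chi_N=\theta$.
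\end{proof}

\begin{thm} \label{thm:qs}
 Let $K\nor H$ be quasi-simple with $p\nmid|\bZ(K)|$, and suppose that $\ov H=H/K\cent HK$ has order prime to $|K|_{p'}$. Let $b\in\Bl(K)$ be $H$-invariant and $P\in\Syl_p(H)$. Then there are $H$-invariant $\theta\in\Irr(b)$ and $\phi\in\IBr(b)$ of height zero such that $\theta$ extends to $KP/\cent PK$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:pgroup}, applied to $K\nor KP/\cent PK$, gives $P$-invariant characters $\theta_0$ and $\phi_0$ with all the required properties except perhaps $H$-invariance. So we may assume that $b$ has positive defect and that $\ov H$ is not a $p$-group. Then $S=K/\bZ(K)$ has a non-trivial automorphism of order prime to $|S|$, and so it is of Lie type by the classification.

The character $\zeta\in\Irr(\bZ(K))$ under $b$ is $H$-invariant, and we may factor out its kernel. The only possible $S$ with an exceptional Schur multiplier is ${}^2B_2(8)$, where the coprime automorphisms move every non-trivial character of the multiplier. Hence $K$ is a central quotient of $\bK^F$, for a simple simply connected algebraic group $\bK$ with Steinberg endomorphism $F$. Let $W$ be the Weyl group of $\bK$.

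By \cite[Thm.~2.5.12]{GLS} we have $\Out(S)=O\rtimes E$. Here $O\cong\bZ(\bK^F)$ consists of the outer diagonal automorphisms, and $E$ is generated by graph automorphisms and the cyclic group $\Phi\le\bZ(E)$ of field automorphisms. Each prime dividing $|O|$, $|\Aut(O)|$ or $|E:\Phi|$ divides $|W|$. By the order formulas \cite[\S24]{MT} and Fermat's little theorem, each prime dividing $|W|$ divides $|\bK^{F'}|$ for every Steinberg endomorphism $F'$. So the elements of $\Out(S)$ of order prime to $|S|$ form a central subgroup contained in $\Phi$. It follows that
\[ \ov H=\ov P\times\langle\gamma\rangle, \]
where $\ov P$ is the image of $P$ and $\gamma\in\Phi$ has order $m$ prime to $p|S|$. We may take $\gamma$ to be the restriction of a Steinberg endomorphism $F_0$ with $F_0^m=F$. Put $K_0=\bK^{F_0}$.

\smallskip\noindent\emph{Case 1: $p$ divides $|K_0|$ and is not the defining characteristic.}
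The order formulas read
\[ |K_0|=q^u\prod_i(q^{d_i}-\epsilon_i),\qquad |\bK^F|=q^{mu}\prod_i(q^{md_i}-\epsilon_i^m). \]
Here $q^2$ is a power of the defining characteristic, $\prod_i d_i=|W|$, and the $\epsilon_i$ are roots of unity of order dividing $|W|$. Work modulo a maximal ideal containing $p$ in the ring of algebraic integers. We have $q^{d_j}\equiv\epsilon_j$ for some $j$, so the multiplicative order of $q$ is prime to $m$. As $p\nmid m$, we get $q^{d_i}\not\equiv\xi\epsilon_i$ for all $i$ and all $m$th roots of unity $\xi\ne1$. Hence $p\nmid|\bK^F:K_0|$, and $\gamma$ centralizes a defect group of $b$.

By Watanabe \cite[Prop.~1]{Wat}, a coprime operator group that stabilizes a block and centralizes one of its defect groups fixes all its irreducible characters. Thus $\gamma$ fixes $\Irr(b)$, and so also $\IBr(b)$, pointwise. Therefore $\theta_0$ and $\phi_0$ are $H$-invariant.

\smallskip\noindent\emph{Case 2: $p\nmid|K_0|$.}
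Then $p\nmid|W|$. So $p$ is good for $\bK$, it does not divide $|\bZ(\bK)|$, and $\ov P$ is cyclic. View $b$ as a block of $\bK^F$. Let $\cB$ be the set of those $\chi\in\Irr(b)$ that lie in a Lusztig series $\cE(\bK^F,s)$ with $s$ a $p'$-element. This set is $H$-stable, and it lies in a single series by Brou\'e--Michel \cite{BM}. By Geck and Hiss \cite{GH,Ge}, the restrictions $\chi^0$ of the $\chi\in\cB$ to $p$-regular elements form a basis of $\mathbb Z\IBr(b)$.

(The last result is usually stated for Frobenius maps. The following argument, which uses standard properties of Lusztig induction \cite[\S3.3]{GM}, includes the Suzuki and Ree groups. As $p\nmid|W|$, centralizers of $p$-elements in $\bK$ and in its dual are Levi subgroups. Let $\chi\in\cE(\bK^F,st)$, where $t$ is the $p$-part of $st$, and let $\bL$ be dual to the centralizer of $t$. Then $\chi=\pm R_\bL^\bK(\hat t\psi)$ with $\psi\in\cE(\bL^F,s)$, so $\chi^0=\pm R_\bL^\bK(\psi)^0$. This gives generation. For independence, let $f$ be a linear combination of characters in $p'$-series with $f^0=0$. If $x$ is a $p$-element, $\bL=\cent{\bK}{x}$ and $y\in\bL^F$ is $p$-regular, then $f(xy)={}^*\!R_\bL^\bK(f)(xy)={}^*\!R_\bL^\bK(f)(y)=0$.)

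By \cite[Lemma~2.2]{MNS}, a field automorphism of coprime order that stabilizes a Lusztig series of $\bK^F$ fixes it pointwise. So $\gamma$ fixes $\cB$, and hence $\IBr(b)$, pointwise, and we take $\phi=\phi_0$. Write $\phi=\sum_{\chi\in\cB}a_\chi\chi^0$. The integers $a_\chi$ are constant on $P$-orbits. Comparing degrees modulo $p\,\nu(b)$ yields a $P$-invariant $\theta\in\cB$ of height zero. It is $H$-invariant, and it extends as required because $\ov P$ is cyclic.

\smallskip\noindent\emph{Case 3: $p$ is the defining characteristic.}
By Humphreys \cite{Hum}, $b$ has maximal defect and contains all ordinary and Brauer characters of $p'$-degree over $\zeta$. As $K$ is perfect, a $P$-invariant irreducible character of $p'$-degree extends to $KP/\cent PK$ by \cite[(6.28)]{Isa}. So it suffices to find $H$-invariant characters of $p'$-degree over $\zeta$. We may assume $\zeta\ne1$.

Let $U\in\Syl_p(K)$. The group $\norm HU$ acts on the abelian $p'$-group $\norm KU/U$ through $\ov H$, hence coprimely. By Glauberman's lemma $\zeta$ has an $\norm HU$-invariant extension to $\norm KU/U$. The inductive McKay condition (see \cite{Sp} and \cite[Thm.~B]{CS}) provides an $\Aut(K)_U$-equivariant bijection $\Irr_{p'}(\norm KU)\to\Irr_{p'}(K)$ that preserves the underlying characters of $\bZ(K)$. Since $H=K\norm HU$, this gives $\theta$.

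For $\phi$ we refine the tensor product construction of \cite[Thm.~2.5]{MNS}. Regard $\zeta$ as a character of $Z=\bZ(\bK^F)$. As $Z\ne1$, we can write $F_0=F_p^{e}\rho$, with $F_p$ the standard Frobenius map and $\rho$ a graph automorphism with $\rho^2=1$. The group $E$ stabilizes $K_0$. Diagonal automorphisms fix $\zeta$ and all of $\IBr(\bK^F)$, so we may replace $\ov P$ by its projection $P_0$ to $E$.

Since $\gamma$ centralizes $Z$, we have $Z\le K_0$. Let $\zeta_1\in\Irr(Z)$ be the unique character with $\zeta_1^m=\zeta$, and let $U_0\in\Syl_p(K_0)$. The Brauer character of $K_0$ induced from $\zeta_1\times1_{U_0}$ is $P_0$-invariant of $p'$-degree. So it has a $P_0$-invariant irreducible constituent $\phi_1$ of $p'$-degree. By Steinberg's theorems $\phi_1$ is afforded by a unique simple $\bK$-module $V$ with $p^e$-restricted highest weight, and
\[ V\otimes V^{F_0}\otimes\cdots\otimes V^{F_0^{m-1}} \]
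affords some $\phi\in\IBr(\bK^F)$. This character is $\gamma$-invariant, has degree $\phi_1(1)^m$ and lies over $\zeta$.

It remains to see that $\phi_1\mapsto\phi$ commutes with $E$, for then $\phi$ is $P_0$-invariant. This is clear for graph automorphisms. The $p^e$-restricted module affording $\phi_1^{F_p}$ arises from $V^{F_p}$ by replacing the last factor in its Steinberg decomposition, which has the form $M^{F_0}$, by $M$. This replacement does not change the restriction of the displayed product to $\bK^F$, and we are done.
\end{proof}

Case~2 cannot be merged with Case~1: the field automorphism of order $5$ of $\SL_2(32)$ moves characters in the principal $31$-block. For this reason we have not used \cite[Prop.~2.4]{MNS}, whose proof assumes that $p$ divides the order of the centre.

\begin{cor} \label{cor:prod}
 Let $G\nor\Gamma$ be admissible, with $G/\bZ(G)$ a non-abelian chief factor of $\Gamma$, and let $B\in\Bl(G)$ be $\Gamma$-invariant. Then $\Irr(B)$ and $\IBr(B)$ each contain a character of height zero that extends to $\Gamma$.
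\end{cor}

\begin{proof}
By \cite[(9.10)]{Nav} we may factor out $\bO_p(\bZ(G))$. Then $G$ is the central product of the $p'$-group $Z=\bZ(G)$ and of quasi-simple groups $K_1,\ldots,K_n$ that are permuted transitively by $\Gamma$. Inflated to $\w G=Z\times K_1\times\cdots\times K_n$, the block $B$ is the product of some $\zeta\in\Irr(Z)$ and of blocks $b_i$ of the $K_i$. Let $\theta_1$ be one of the two characters given by Theorem~\ref{thm:qs} for $b_1$ and $H=\norm\Gamma{K_1}$. Put $\theta_i=\theta_1^g$ whenever $K_i=K_1^g$. Then $\zeta\times\theta_1\times\cdots\times\theta_n$ defines a $\Gamma$-invariant character $\chi$ of height zero in $B$. This settles the Brauer case.

In the ordinary case we must extend $\chi$ to $GP$, where $P\in\Syl_p(\Gamma)$. By Theorem~\ref{thm:qs} and Sylow's theorem, $\theta_i$ extends to a representation of $K_i\norm P{K_i}$ that is trivial on $\cent P{K_i}$. Inflate it to $\w G\rtimes\norm P{K_i}$ and tensor induce to $\w G\rtimes P$. Multiply these representations, one for each $P$-orbit on the $K_i$, with each other and with $\zeta$, extended trivially on $P$ and the $K_i$. The result extends the inflation of $\chi$ to $\w G$.

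An element of $P\cap K_i$ centralizes all $K_j$ with $j\ne i$. So it acts in the same way whether viewed in $P$ or in $\w G$. Such elements generate $P\cap G$, and hence the representation factors through $GP$.
\end{proof}

\section{Twisted group algebras and Dade's ramification group} \label{sec:dade}

We need a form of Clifford theory that involves no choices and treats ordinary and Brauer characters together. The ideas in this section are Dade's \cite{Dade}. They were applied to coprime actions, one character at a time, in \cite[\S5]{MNS}.

Let $\cO$ be the localization of the ring of algebraic integers at the maximal ideal used to define Brauer characters, and let $k$ be its residue field. Let $\KK$ be $\ov\QQ$ or $k$. Characters are understood to be ordinary or Brauer characters accordingly.

Let $T=\bigoplus_{x\in Q}T_x$ be a twisted group algebra of a finite group $Q$ over $\KK$. A \emph{cover} of $T$ is a finite group $Y$ of homogeneous units that meets every $T_x$. Then $Z_Y=Y\cap\KK^\times$ is central and $Y/Z_Y\cong Q$. The simple $T$-modules correspond to the irreducible characters of $Y$ over the tautological character $\lambda$ of $Z_Y$. The homogeneous units whose left multiplication on $T$ has determinant $1$ form the \emph{standard cover}. It is stable under all automorphisms of $T$ that permute the $T_x$, and its $|Z_Y|$ divides $|Q|$.

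If $\KK=k$, put $\ov T=T$. If $\KK=\ov\QQ$, let $T_\cO$ be the $\cO$-span of a cover and put $\ov T=k\otimes_\cO T_\cO$. This is independent of the cover, since $T_\cO$ is spanned by the homogeneous elements that are integral over $\cO$. In both cases $\ov Y=Y/\bO_p(Z_Y)$ is a cover of $\ov T$, and it is standard if $Y$ is. By \cite[(9.10)]{Nav} we can identify the blocks of $Y$ covering $\bl(\lambda)$ with the block idempotents of $\ov T$.

Now let $N\nor G$, and let $\theta$ be afforded by a simple $\KK N$-module $V$ with annihilator $I$. Then
\[ \KK G_\theta/I\,\KK G_\theta=\End(V)\otimes T_\theta, \]
where the centralizer $T_\theta$ of $\End(V)$ is a twisted group algebra of $G_\theta/N$. An element $g\in G_\theta$ acts on $T_\theta$ as conjugation by a unit of degree $gN$. If $Y$ is a cover of $T_\theta$, we get a bijection $\chi\mapsto\wh\chi$ from the irreducible characters of $G$ over $\theta$ to those of $Y$ over $\lambda$. Namely, the Clifford correspondent of $\chi$ is afforded by $V\otimes V'$, where $V'$ affords $\wh\chi$. In particular $\chi(1)=|G:G_\theta|\theta(1)\wh\chi(1)$. For $N\le U\le G$ the same holds for $U$ and the preimage $Y_U$ of $U_\theta/N$ in $Y$. For ordinary characters these bijections preserve restriction multiplicities.

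Suppose that $A$ acts coprimely on $G$ and stabilizes $N$ and $\theta$, and let $Y$ be the standard cover. Then $A$ acts coprimely on $Y$ and centralizes $Z_Y$, and the above bijections are equivariant. Fixed points of a coprime action map onto the fixed points in a quotient, so
\begin{equation} \label{eq:fix}
 \cent YA=Y_{N\cent GA}.
\end{equation}
In particular, \emph{every irreducible character of $N\cent GA$ over $\theta$ is $A$-invariant}.

Next let $b\in\Bl(N)$ have idempotent $e_b\in kN$. The centralizer of $N$ in $kG_be_b$ is graded by $G_b/N$. The degrees that contain a unit form a normal subgroup $L/N$ of $G_b/N$, and $L=G[b]$ is Dade's ramification group. Clearly $U[b]=U\cap L$ for $N\le U\le G$. We use two facts from \cite{Dade}; see also \cite[\S3]{Mur}. The group $L$ fixes every character in $\Irr(b)\cup\IBr(b)$, and each block of $L$ covering $b$ is covered by a unique block of $G_b$.

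Let $\Lambda=\bigoplus_{x\in L/N}\Lambda_x$ be the centralizer of $N$ in $kLe_b$. Its identity component $\Lambda_1=\bZ(kNe_b)$ is local and central in $\Lambda$. Hence
\[ \Delta=\Lambda/J(\Lambda_1)\Lambda \]
is a twisted group algebra of $L/N$ over $k$.

\begin{lem} \label{lem:delta}
 The map $\Lambda\to\Delta$ induces a bijection from $\Bl(L|b)$ to the set of block idempotents of $\Delta$.
\end{lem}

\begin{proof}
The map sends $\bZ(kLe_b)$ into $\bZ(\Delta)$ with nilpotent kernel. So it suffices to show that every central idempotent $f$ of $\Delta$ lies in the image of $\bZ(kLe_b)$. By \cite[(3.8)]{Nav}, applied to a cover, $f$ is supported on $p$-regular elements of $L/N$.

Let $x\in L/N$ have order $m$ prime to $p$. Taking $m$th powers is bijective on $1+J(\Lambda_1)$. So the $u\in\Lambda_x$ with $u^m\in k^\times e_b$ span a line, which maps onto $\Delta_x$. These lines are permuted by $L$, and $f$ has a unique preimage $f'$ in their sum. A unit of $\Lambda_{gN}$ has the form $vg$ with $v\in(kNe_b)^\times$, so $g\in L$ acts on $\Lambda$ as conjugation by that unit. Hence $L$ fixes $f$, and therefore $f'$. Thus $f'\in\bZ(kLe_b)$.
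\end{proof}

For a block idempotent $f$ of $\Delta$, take the corresponding block of $L$, the unique block of $G_b$ covering it, and then its Fong--Reynolds correspondent in $G$. Denote the result by $f^G$. Every block in $\Bl(G|b)$ has this form, and $f_1^G=f_2^G$ exactly when $f_1$ and $f_2$ are $G_b$-conjugate.

\begin{prop} \label{prop:dade}
 Let $\theta\in\Irr(b)\cup\IBr(b)$. Then $\Delta$ is canonically isomorphic to the subalgebra of $\ov T_\theta$ graded by $L/N$, compatibly with automorphisms and with passage to subgroups $N\le U\le G$. Let $\chi$ be an irreducible character of $G$ over $\theta$, and let $d\in\ov T_\theta$ be the block of $\wh\chi$. Then $\bl(\chi)=f^G$ for every block idempotent $f$ of $\Delta$ with $df\ne0$.
\end{prop}

\begin{proof}
The natural map sends the centralizer of $N$ in $\KK L$ into $T_\theta$. In the ordinary case the $N$-class sums in $L$ go to integral homogeneous elements, so the map can be reduced to $k$. In both cases we get a unital graded homomorphism $\Lambda\to\ov T_\theta$. It kills $J(\Lambda_1)$, and so it induces the stated isomorphism.

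Since $df\ne0$, the restriction of $\wh\chi$ to $Y_L$ has an irreducible constituent $\wh\psi$ in the block $f$. A block idempotent of $L$ acts on $V\otimes V'$ through its image in $T_\theta$. So the character $\psi$ of $L$ lies in the block corresponding to $f$. The Clifford correspondent of $\chi$ lies over $\psi$. Inducing it to $G_b$ and then to $G$ shows that $\bl(\chi)=f^G$.
\end{proof}

\section{The Glauberman--Isaacs correspondence and blocks} \label{sec:glau}

In this section and the next, $A$ acts coprimely on $G$ and $C=\cent GA$. We write $\chi^{*A}$ for $\chi^*$ when the acting group has to be named. We use the following standard properties; see \cite{Gl}, \cite[Ch.~13]{Isa} and \cite[Lemma~2.5]{Wo79}.

\begin{enumerate}[(G1)]
 \item The correspondence depends only on the image of $A$ in $\Aut(G)$. It commutes with isomorphisms of actions and with Galois automorphisms.
 \item If $N\nor G$ is $A$-stable and $\theta\in\Irr_A(N)$, then $\Irr_A(G|\theta)$ is mapped onto $\Irr(C|\theta^*)$, and $(\psi^G)^*=(\psi^*)^C$ for $\psi\in\Irr_A(G_\theta|\theta)$.
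 \item If $A$ is solvable and $A_0\nor A$, then $\chi^{*A}=(\chi^{*A_0})^{*A/A_0}$.
 \item If $A$ is an $r$-group for a prime $r$, then $\chi^*$ is the only irreducible constituent of $\chi_C$ with multiplicity prime to $r$.
 \item If $A=\langle a\rangle$ and $\w\chi$ extends $\chi$ to the semidirect product $GA$, then there is a root of unity $\epsilon$ with $\w\chi(xa)=\epsilon\chi^*(x)$ for all $x\in C$.
\end{enumerate}

For solvable $A$ the correspondence commutes with inflation and with direct products of $A$-stable groups, by (G3) and (G4). Our starting point is a block form of Brauer's permutation lemma, for which we claim no novelty.

\begin{prop} \label{prop:cyclic}
 Let $A$ be solvable. Then there is a map $\beta_G:\Bl(C)\to\Bl_A(G)$ with $\beta_G(\bl(\chi^*))=\bl(\chi)$ for all $\chi\in\Irr_A(G)$. If $A$ is cyclic, then every $B\in\Bl_A(G)$ satisfies
 \begin{equation} \label{eq:count}
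  |\IBr_A(B)|=\sum_{\beta_G(c)=B}|\IBr(c)|.
 \end{equation}
\end{prop}

\begin{proof}
By (G3) we may assume $A=\langle a\rangle$. We may also assume that $p$ divides $|G|$, so that $p\nmid|A|$. By the Schur--Zassenhaus theorem each element of the coset $Ga$ is $G$-conjugate to some $xa$ with $x\in C$, and $x$ is unique up to $C$-conjugacy. Moreover $\cent G{xa}=\cent Cx$. So evaluation at the elements $xa$ is an isometry from the space $\mathcal V$ of $G$-invariant functions on the $p$-regular elements of $Ga$ onto the space of class functions on the $p$-regular elements of $C$. We identify these spaces.

Let $\chi,\psi\in\Irr_A(G)$ lie in different blocks, and let $\w\chi,\w\psi$ be extensions to $GA$. For each $\mu\in\Irr(A)$ the characters $\mu\w\chi$ and $\w\psi$ lie in different blocks, so their inner product $[\mu\w\chi,\w\psi]^0$ over $p$-regular elements is zero. Multiply by $\ov{\mu(a)}$ and sum over $\mu$. By (G5) this gives $[\chi^*,\psi^*]^0=0$. Blocks are the connected components for the relation $[\ ,\ ]^0\ne0$ by \cite[(3.19)]{Nav}. Hence $\beta_G$ exists.

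Let $\mathcal U_B$ be spanned by the $(\chi^*)^0$ with $\chi\in\Irr_A(B)$. Its dimension is the right side of \eqref{eq:count}, and $\mathcal V=\bigoplus_B\mathcal U_B$. Extend each $\phi\in\IBr_A(G)$ to some $\w\phi\in\IBr(GA)$. The function that equals $\w\phi$ on $Ga$ and is zero elsewhere is a non-zero linear combination of the extensions $\mu\w\phi$ of $\phi$. So the restrictions of the $\w\phi$ to $Ga$ are linearly independent. Let $\mathcal V_B\subseteq\mathcal V$ be the span of those with $\phi\in\IBr_A(B)$.

An irreducible Brauer character of $GA$ over a non-invariant character of $G$ vanishes on $Ga$. Decomposing $\w\chi^0$ therefore shows that $\mathcal U_B\subseteq\mathcal V_B$. The sum of the $\mathcal V_B$ is direct, so equality holds for all $B$.
\end{proof}

By (G2) the maps $\beta$ respect covering: if $N\nor G$ is $A$-stable and $c$ covers $c_0\in\Bl(C\cap N)$, then $\beta_G(c)$ covers $\beta_N(c_0)$. They also commute with factoring out an $A$-stable central $p$-subgroup.

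\begin{cor} \label{cor:nilp}
 Let $A$ be solvable, and suppose that $G=QC$ for an $A$-stable $Q\nor G$ that is a $p$-group or a $p'$-group. Then \eqref{eq:count} holds for all $B\in\Bl_A(G)$.
\end{cor}

\begin{proof}
Let $Q$ be a $p$-group. Then $A$ fixes $\IBr(G)=\IBr(G/Q)$ pointwise, and restriction is a bijection onto $\IBr(C)$. Each $\phi\in\IBr(G)$ is a constituent of $\chi^0$ for some $\chi\in\Irr(G/Q)$. Here $\chi$ is $A$-invariant with $\chi^*=\chi_C$. So $\beta_G(\bl(\phi_C))=\bl(\phi)$, as required.

Let $Q$ be a $p'$-group. By Glauberman's lemma $B$ covers some $\theta\in\Irr_A(Q)$, so $A$ fixes $\Irr(B)$ pointwise by \eqref{eq:fix}. We prove \eqref{eq:count} for all blocks with this last property, by induction on $|A|$. Note that $A$ then fixes $\IBr(B)$ pointwise too. Let $A_0\nor A$ have prime index. By induction $|\IBr(B)|=\sum|\IBr(c')|$, summed over the blocks $c'$ of $\cent G{A_0}$ that are mapped to $B$. By (G1) the group $A/A_0$ fixes each $\Irr(c')$, and so each $\IBr(c')$, pointwise. Now apply Proposition~\ref{prop:cyclic} to $A/A_0$ and use (G3).
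\end{proof}

The next two lemmas show that the Glauberman correspondence is compatible with the Clifford theory of Section~\ref{sec:dade}.

\begin{lem} \label{lem:res}
 Let $A$ be solvable, let $U\le G$ be $A$-stable and let $\chi\in\Irr_A(G)$. If $\chi_U$ is irreducible, or if $[G,A]\le U$, then
 \[ (\chi^*)_{C\cap U}=\sum_{\psi\in\Irr_A(U)}[\chi_U,\psi]\,\psi^*. \]
\end{lem}

\begin{proof}
By (G3) and induction we may assume $A=\langle a\rangle$. Let $\w\chi$ extend $\chi$ to $GA$. It suffices to show that $\w\chi_{UA}=\sum_\psi[\chi_U,\psi]\w\psi$ for suitable extensions $\w\psi$. Indeed, (G5) then gives the formula up to a root of unity in each term, and multiplicities are non-negative. The claim is clear if $\chi_U$ is irreducible.

Suppose that $N=[G,A]\le U$. As $G=NC$, Glauberman's lemma shows that every irreducible constituent $\theta$ of $\chi_N$ is $A$-invariant. Consider the $\theta$-homogeneous component $V\otimes V'$ of a module affording $\w\chi$. By \eqref{eq:fix} the element $a$ centralizes $T_\theta$, whose image is $1\otimes\End(V')$. So $a$ acts as an element of $\End(V)\otimes1$. Hence $a$ acts on the whole module as some element of $\ov\QQ N$. Therefore every $U$-submodule is $A$-stable, and isomorphic $U$-submodules are isomorphic as $UA$-modules. This proves the claim.
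\end{proof}

\begin{lem} \label{lem:rel}
 Let $A$ be solvable, $N\nor G$ be $A$-stable and $\theta\in\Irr_A(N)$. Let $Y$ be the standard cover of $T_\theta$. For $\chi\in\Irr_A(G|\theta)$ define $\psi\in\Irr(NC|\theta)$ by $\wh\psi=(\wh\chi)^*$. Then $\psi^*=\chi^*$.
\end{lem}

\begin{proof}
Take a chief series $1=A_0<\cdots<A_n=A$ and put $G_i=N\cent G{A_i}$. By \eqref{eq:fix} there is an $A_i$-invariant $\chi_i\in\Irr(G_i|\theta)$ with $\wh{\chi_i}=(\wh\chi)^{*A_i}$. We show by induction that $\chi_i^{*A_i}=\chi^{*A_i}$. The case $i=0$ is trivial, and the case $i=n$ is the lemma.

Let $R=A_i/A_{i-1}$ be an $r$-group. By (G3) and (G4) in $Y$, the multiplicity of $\chi_i$ in the restriction of $\chi_{i-1}$ is prime to $r$. Put
\[ \alpha=\chi_{i-1}^{*A_{i-1}}=\chi^{*A_{i-1}},\qquad \delta=\chi_i^{*A_{i-1}},\qquad U=\cent{G_i}{A_{i-1}}. \]
Since $[G_{i-1},A_{i-1}]\le N\le G_i$, Lemma~\ref{lem:res} shows that this multiplicity equals $[\alpha_U,\delta]$. The group $R$ has the same fixed points $C_i=\cent G{A_i}$ on $U$ and on $\cent G{A_{i-1}}$. The constituents of $\alpha_U$ that are not $R$-invariant fall into orbits of length divisible by $r$. So (G4) for $U$ gives
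\[ [\alpha_{C_i},\delta^{*R}]\equiv[\alpha_U,\delta]\,[\delta_{C_i},\delta^{*R}]\not\equiv0\pmod r. \]
Hence $\alpha^{*R}=\delta^{*R}$, and (G3) completes the induction.
\end{proof}

If $A$ is not solvable, then $G$ has odd order and is solvable. This case is covered by the following result, which is close to work of Uno \cite{Uno} and Wolf \cite{Wo87}.

\begin{prop} \label{prop:psolv}
 Let $G$ be $p$-solvable and $B\in\Bl_A(G)$. Then the correspondents of the characters in $\Irr_A(B)$ make up a union of blocks $c_i$ of $C$, and $|\IBr_A(B)|=\sum_i|\IBr(c_i)|$.
\end{prop}

\begin{proof}
We first show that
\begin{equation} \label{eq:psolv}
 |\IBr_A(G|\theta)|=|\IBr(C|\theta^*)|
\end{equation}
whenever $N\nor G$ is an $A$-stable $p'$-subgroup and $\theta\in\Irr_A(N)$.

Suppose that $G=NC$. Then all characters over $\theta$ of subgroups containing $N$ are $A$-invariant. By the Clifford correspondence we may assume that $\theta$ is $G$-invariant. The class of $xN$ is called $\theta$-good if $\theta$ extends to $N\langle x,y\rangle$ whenever $[x,y]\in N$. By Gallagher \cite{Gal}, the span of $\Irr(G|\theta)$ has a basis consisting of one function supported on each $\theta$-good class. So $|\IBr(G|\theta)|$ is the number of $\theta$-good $p$-regular classes of $G/N$. For abelian $U/N$, the character $\theta$ extends to $U$ if and only if $|\Irr(U|\theta)|=|U:N|$, and we have $|\Irr(U|\theta)|=|\Irr(C\cap U|\theta^*)|$ by (G2). Thus $G/N\cong C/(C\cap N)$ matches the $\theta$-good classes with the $\theta^*$-good ones, which gives \eqref{eq:psolv}.

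In general we use induction on $|G:N|$. Let $Y$ be the standard cover of $T_\theta$ over $k$. By the previous case and \eqref{eq:fix}, the two sides of \eqref{eq:psolv} are $|\IBr_A(Y|\lambda)|$ and $|\IBr(\cent YA|\lambda)|$. So we may assume that $N\le\bZ(G)\cap C$ and $N<G$. If $\bO_p(G)\ne1$, we factor it out and apply induction. Otherwise $M=\bO_{p'}(G)>N$. By Glauberman's lemma and (G2), equation \eqref{eq:psolv} is then the sum of the corresponding equations for representatives of the $C$-orbits on $\Irr_A(M|\theta)$.

We now prove the proposition by induction on $|G|$. Let $N=\bO_{p'}(G)$ and choose $\theta\in\Irr_A(N)$ under $B$. If $G_\theta=G$, then $B$ consists of all characters over $\theta$ by \cite[(10.20)]{Nav}. As $\Irr(C|\theta^*)$ is a union of blocks, we are done by (G2) and \eqref{eq:psolv}. Otherwise the proposition holds for the Fong--Reynolds correspondent of $B$ in $G_\theta$. It follows for $B$ from (G2) and the Fong--Reynolds theorem for $C_{\theta^*}=C\cap G_\theta$ in $C$.
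\end{proof}

\section{Exchanging the acting group for a cyclic one} \label{sec:cyc}

This section contains the key step towards Theorem~\ref{thm:count}. We first recall the effect of permuting direct factors. The Galois twist that appears here is the reason for the fake Galois actions in \cite{SV}.

\begin{lem} \label{lem:perm}
 Let $A$ be solvable and permute the factors of $G=H_1\times\cdots\times H_n$ transitively, and put $A_1=\norm A{H_1}$. If $\chi=\eta_1\times\cdots\times\eta_n\in\Irr_A(G)$, then
 \[ \chi^*(x)=\eta_1^{*A_1}(x_1^n)\qquad\text{for all }x=(x_1,\ldots,x_n)\in C. \]
\end{lem}

\begin{proof}
We use induction on $|A|$. Let $A_0\nor A$ have prime index $r$. Suppose first that $A_0$ is transitive on the factors. The first projection identifies $\cent G{A_0}$ with $\cent{H_1}{A_0\cap A_1}$, and the action of $A/A_0$ with that of $A_1/(A_0\cap A_1)$. By induction $\chi^{*A_0}$ is the Galois conjugate $y\mapsto\eta_1^{*(A_0\cap A_1)}(y^n)$. Now apply (G1) and (G3).

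Otherwise $A_1\le A_0$, and $\cent G{A_0}$ is a direct product of $r$ factors permuted cyclically by $A/A_0$. By induction the restriction of $\chi^{*A_0}$ to the diagonal subgroup $C$ is $\xi^r$, where $\xi\in\Irr(C)$ is given by $\xi(x)=\eta_1^{*A_1}(x_1^{n/r})$. We have $\xi(x)^r\equiv\xi(x^r)\pmod r$ and $r\nmid|C|$. So the irreducible character $x\mapsto\xi(x^r)$ has multiplicity $1$ modulo $r$ in $\xi^r$. By (G3) and (G4) it equals $\chi^*$.
\end{proof}

\begin{thm} \label{thm:exchange}
 Let $A$ be solvable. Suppose that $G=NC$, where $N\nor G$ is $A$-stable, $\bZ(N)\le C$ and $N/\bZ(N)$ is a non-abelian chief factor of $GA$. Then there is $\sigma\in\Aut(G)$ of order dividing $|A|$ such that
 \begin{enumerate}[\rm(a)]
  \item $\cent G\sigma=C$,
  \item $\sigma$ and $A$ have the same fixed points on $\Irr(G)$ and on $\IBr(G)$,
  \item $\chi^{*\langle\sigma\rangle}=\chi^{*A}$ for all $\chi\in\Irr_A(G)$.
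 \end{enumerate}
 In particular, \eqref{eq:count} holds for all $B\in\Bl_A(G)$.
\end{thm}

\begin{proof}
Put $Z=\bZ(N)$. Let $K$ be a component of $N$, and let $M$ be the product of $Z$ with all $C$-conjugates of $K$. Let $A_1=\norm AM$, with right transversal $t_1=1,t_2,\ldots,t_n$ in $A$. The group $C\times A$ is transitive on the components of $N$. So $N$ is the central product of the $C$-stable groups $M^{t_i}$.

By Glauberman's lemma $A_1$ normalizes one $C$-conjugate of $K$, and hence all of them. An element of $A_1$ that centralizes $K$ centralizes $M$. By the classification, a group acting faithfully and coprimely on a quasi-simple group is cyclic (see the proof of Theorem~\ref{thm:qs}). Thus $A_1$ induces on $M$ a cyclic group $\langle a\rangle$, which commutes with the action of $C$.

Consider the $C$-equivariant epimorphism
\[ M^n\to N,\qquad(m_1,\ldots,m_n)\mapsto m_1^{t_1}\cdots m_n^{t_n}. \]
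Its kernel consists of the tuples in $Z^n$ with product $1$. The wreath product $\langle a\rangle\wr S_n$ acts on $M^n$, commutes with $C$ and preserves this kernel. So it acts on $N$. The action of $A$ on $N$ comes from the usual homomorphism $A\to\langle a\rangle\wr S_n$ defined by the transversal. Define $\sigma\in\langle a\rangle\wr S_n$ by
\[ (m_1,\ldots,m_n)^\sigma=(m_n^a,m_1,\ldots,m_{n-1}). \]
Its order $n\,o(a)$ divides $|A|$.

For both $A$ and $\sigma$, the fixed points on $M^n$ are the $(m,\ldots,m)$ with $m^a=m$. Likewise, for both, the invariant irreducible ordinary or Brauer characters of $M^n$ are the $\theta\times\cdots\times\theta$ with $\theta^a=\theta$. Both actions are coprime, so $\cent N\sigma=\cent NA=N\cap C$. Hence $\sigma$ extends to an automorphism of $G=NC$ that is trivial on $C$, and (a) holds. By Glauberman's lemma and \eqref{eq:fix}, an irreducible character of $G$ is invariant under either group if and only if it lies over an invariant character of $N$. This gives (b).

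For (c), let $*$ refer to either $A$ or $\langle\sigma\rangle$, and fix $x\in C$. We compute $\chi^*(x)$ in a way that does not depend on the choice. By Lemma~\ref{lem:res} we may replace $G$ by $N\langle x\rangle$, and $\chi$ by an invariant irreducible character $\psi$ of this group.

Suppose that $\psi_N$ is reducible. Then $\psi$ lies over an invariant $\vartheta\in\Irr(N)$ that is moved by $x$. By (G1) and (G2), $\psi^*$ lies over $\vartheta^*$, which is also moved by $x$. So $\psi^*$ is induced from a normal subgroup of $(C\cap N)\langle x\rangle$ not containing $x$, and $\psi^*(x)=0$.

Suppose that $\psi_N$ is irreducible. Inflate $\psi$ to $M^n\rtimes\langle x\rangle$. It extends some $\theta\times\cdots\times\theta$, with $\theta\in\Irr(M)$ fixed by $a$ and $x$. Put $H=M\rtimes\langle x\rangle$, and let $a$ act on $H$ fixing $x$. Embed $M^n\rtimes\langle x\rangle$ in $H^n$ by $x\mapsto(x,\ldots,x)$. This embedding commutes with $\langle a\rangle\wr S_n$. As $n$ is prime to $o(x)$, there is an extension $\eta\in\Irr(H)$ of $\theta$ such that $\eta\times\cdots\times\eta$ restricts to $\psi$. By \eqref{eq:fix} the character $\eta$ is $a$-invariant. Both acting groups are transitive on the factors of $H^n$, and in both the stabilizer of the first factor induces $\langle a\rangle$ on it. Lemmas~\ref{lem:res} and~\ref{lem:perm} now give
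\[ \psi^*(x)=(\eta\times\cdots\times\eta)^*(x,\ldots,x)=\eta^{*\langle a\rangle}(x^n) \]
in either case. This proves (c).

By (a)--(c), neither side of \eqref{eq:count} changes when $A$ is replaced by $\langle\sigma\rangle$. So the last assertion follows from Proposition~\ref{prop:cyclic}.
\end{proof}

\section{Reduction} \label{sec:red}

We now deduce the main theorems from the special cases treated above. In Theorem~\ref{thm:height} each of (ii) and (iii) clearly implies (i). The converse is the case $\Gamma=GA$ of the following statement.

\begin{thm} \label{thm:ext}
 Let $G\nor\Gamma$ be admissible and let $B\in\Bl(G)$ be $\Gamma$-invariant. Then $\Irr(B)$ and $\IBr(B)$ each contain a character of height zero that extends to $\Gamma$.
\end{thm}

\begin{proof}
We treat ordinary and Brauer characters together, by induction on $|G:\bZ(G)|$. If $G$ is nilpotent, take the unique irreducible character in $B$ that is trivial on $\bO_p(G)$. It extends because $G/\bO_p(G)$ is a normal Hall subgroup of $\Gamma/\bO_p(G)$. By Corollary~\ref{cor:prod} we may therefore assume that there is $N\nor\Gamma$ with $\bZ(G)<N<G$. Choose $N$ maximal, and let $b\in\Bl(N)$ be covered by $B$.

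We have $\Gamma=G\Gamma_b$. If $G_b<G$, apply induction to $G_b\nor\Gamma_b$ and the Fong--Reynolds correspondent of $B$, and induce the resulting extension to $\Gamma$. So we may assume that $b$ is $\Gamma$-invariant. Then $L=G[b]$ is normal in $\Gamma$, and so $L=G$ or $L=N$.

Let $\pi$ be the set of prime divisors of $|G|_{p'}$, and let $P\in\Syl_p(G)$. The normal Hall $\pi$-subgroup $\norm GP/P$ of $\norm\Gamma P/P$ has a complement $X/P$. Then $X$ is a Hall $\pi'$-subgroup of $\Gamma$ with $\Gamma=GX$, and $N\nor NX$ is admissible. By induction $b$ contains a character $\theta$ of height zero that extends to $NX$. In particular $\Gamma=G\Gamma_\theta$ and $p\nmid|G:G_\theta|$.

Form $T_\theta$ for $N\nor\Gamma$. Its cohomology class is trivial on $NX/N$, so its order divides the $\pi$-number $|\Gamma_\theta:NX|$. Hence $T_\theta$ has a cover $Y$ with $Z_Y$ a $\pi$-group. Then $Y_G\nor Y$ is admissible and $|Y_G:\bZ(Y_G)|\le|G:N|<|G:\bZ(G)|$. We choose a $Y$-invariant block $d$ of $Y_G$ over $\lambda$ as follows.

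If $L=G$, let $d$ be the block corresponding to $B$ under Lemma~\ref{lem:delta} and Proposition~\ref{prop:dade}. It is $Y$-invariant because $B$ is $\Gamma$-invariant. Any $\phi\in\IBr(B)$ lies over some $\eta\in\IBr(b)$. By Proposition~\ref{prop:dade}, applied to $\eta$, the ratio $\phi(1)/\eta(1)$ is the dimension of a simple $\Delta$-module in $d$. Hence $\nu(B)\ge\nu(b)\nu(d)$.

If $L=N$, then $B$ is the only block covering $b$. Let $Q\in\Syl_p(Y_G)$. Then $\norm{Y_G}Q/Q$ is a normal Hall subgroup of $\norm YQ/Q$. By (G2), applied to a complement, it has an $\norm YQ$-invariant irreducible character $\xi$ over $\lambda$. Regard $\xi$ as a character of $\norm{Y_G}Q$ and put $d=\bl(\xi)^{Y_G}$. This block has defect group $Q$, lies over $\lambda$, and is invariant under $Y=Y_G\norm YQ$. As $\nu(d)=1$, we again have $\nu(B)\ge\nu(b)\nu(d)$.

By induction $d$ contains a character $\wh\chi$ of height zero that extends to $Y$. In both cases the corresponding character $\chi$ of $G$ lies in $B$. We have $\chi(1)_p=\nu(b)\nu(d)\le\nu(B)$, so $\chi$ has height zero. Its Clifford correspondent extends to $\Gamma_\theta$. As $\Gamma=G\Gamma_\theta$, inducing that extension to $\Gamma$ gives an extension of $\chi$.
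\end{proof}

\begin{exmp} \label{ex:sharp}
Let $\ell\ne p$ be a prime, and let $\FF$ be a finite field of characteristic $p$ with an element $\omega$ of multiplicative order $\ell^2$. Put $G=(\FF\rtimes\langle y\rangle)\times\langle z\rangle$, where $y$ and $z$ have order $\ell$ and $y$ acts on the additive group $\FF$ as $\omega^\ell$. Let $A=\langle a\rangle$, where $a$ acts on $\FF$ as $\omega$, sends $y$ to $yz$ and fixes $z$. Then $(|A|,|G|)=\ell^2$.

The characters over a fixed faithful character of $\langle z\rangle$ form one $p$-block $B$, which is $A$-invariant. Non-trivial characters of $\FF$ have $A$-orbits of length $\ell^2$ and $G$-orbits of length $\ell$. So an $A$-invariant $\chi$ in $\Irr(B)$ or $\IBr(B)$ would be trivial on $\FF$, hence linear. But then $\chi(yz)\ne\chi(y)$. Thus $B$ has no invariant irreducible character of either kind.
\end{exmp}

We turn to Theorem~\ref{thm:count}, and put $C=\cent GA$. That $t\ge1$ follows from Theorem~\ref{thm:height}. By Proposition~\ref{prop:psolv} and the odd order theorem we may assume that $A$ is solvable. By Proposition~\ref{prop:cyclic} only \eqref{eq:count} remains to be shown. We use induction on $|G:Z|$, where $Z=\bZ(G)\cap C$. The case $G=Z$ is trivial. So let $N/Z$ be a chief factor of $GA$ with $N\le G$.

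\begin{lem} \label{lem:NC}
 We may assume that $G=NC$.
\end{lem}

\begin{proof}
Suppose that $H=NC<G$, so that \eqref{eq:count} holds for $H$ by induction. By Glauberman's lemma $B$ covers some $b\in\Bl_A(N)$. Let $L$ and $\Delta$ be attached to $G$ and $b$ as in Section~\ref{sec:dade}, and let $X$ be the standard cover of $\Delta$. The corresponding algebra $\Delta_H$ for $H$ is the part of $\Delta$ graded by $(H\cap L)/N=\cent{L/N}A$. So $\cent XA$ is a cover of $\Delta_H$. In particular all blocks in $\Bl(H|b)$ are $A$-invariant, and $\beta_X$ maps blocks of $\Delta_H$ to blocks of $\Delta$. By (G1) this map commutes with $C_b$. Since $H_b=NC_b$, we obtain a well-defined map
\[ \beta_b:\Bl(H|b)\to\Bl(G|b),\qquad f^H\mapsto\beta_X(f)^G. \]
Put $\cB=\beta_b^{-1}(B)$. We show that $B$ corresponds to $\cB$ both for ordinary and for Brauer characters.

Let $\theta\in\Irr_A(b)\cup\IBr_A(b)$, and let $Y$ be the standard cover of $T_\theta$. Let $\chi$ and $\psi$ be irreducible characters over $\theta$ of $G$ and $H$, respectively. We claim:
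\begin{equation} \label{eq:square}
 \text{if }\bl(\wh\chi)=\beta_Y(\bl(\wh\psi)),\text{ then }\bl(\chi)=\beta_b(\bl(\psi)).
\end{equation}
Indeed, $\ov T_\theta$ is a free left $\Delta$-module, so $X$ is contained in the standard cover $\ov Y$. It is normal there because $L\nor G_\theta$. View $d=\bl(\wh\psi)$ as a block of $\cent{\ov Y}A$, and let $f$ be a block of $\cent XA$ that it covers. Then $\beta_Y(d)$, viewed as a block of $\ov Y$, covers $\beta_X(f)$. Proposition~\ref{prop:dade} gives $\bl(\psi)=f^H$ and $\bl(\chi)=\beta_X(f)^G$, which proves \eqref{eq:square}.

Now take an $A$-invariant irreducible ordinary or Brauer character of $G$ or of $H$ in a block covering $b$. Apply Glauberman's lemma to the action of $G_b$ or $H_b$ on those constituents of its restriction to $N$ that lie in $b$. It shows that the $A$-invariant ones among them form exactly one $C_b$-orbit.

Let $\theta\in\Irr_A(b)$. Lemma~\ref{lem:rel} gives a bijection $\Irr_A(G|\theta)\to\Irr_A(H|\theta)$, $\chi\mapsto\psi$, with $\chi^*=\psi^*$. By \eqref{eq:square}, $\chi$ lies in $B$ if and only if $\bl(\psi)\in\cB$. Letting $\theta$ vary, we conclude that
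\begin{equation} \label{eq:ord}
 \beta_G^{-1}(B)=\beta_H^{-1}(\cB).
\end{equation}

Let $\theta\in\IBr_A(b)$. Since $|Y:Z_Y|\le|G:N|<|G:Z|$, equation \eqref{eq:count} holds for $Y$. So there is a bijection $\IBr(\cent YA|\lambda)\to\IBr_A(Y|\lambda)$ that sends characters in a block $d$ into $\beta_Y(d)$. By \eqref{eq:fix} and \eqref{eq:square} it follows that
\[ |\IBr_A(B|\theta)|=\sum_{B'\in\cB}|\IBr_A(B'|\theta)|. \]
Sum over representatives $\theta$ of the $C_b$-orbits on $\IBr_A(b)$. Using \eqref{eq:count} for $H$ together with \eqref{eq:ord}, we get
\[ |\IBr_A(B)|=\sum_{B'\in\cB}|\IBr_A(B')|=\sum_{\beta_G(c)=B}|\IBr(c)|, \]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Lemma~\ref{lem:NC} we have $G=NC$. If $N/Z$ is abelian, it is an $\ell$-group for some prime $\ell$. Then $N=\bO_\ell(N)Z$, so $G=\bO_\ell(N)C$ and Corollary~\ref{cor:nilp} applies. If $N/Z$ is non-abelian, then $\bZ(N)=Z\le C$ and Theorem~\ref{thm:exchange} applies.
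\end{proof}

\end{document}
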